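# Long conjugators in hierarchically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how hard the conjugacy problem can be in a hierarchically hyperbolic group (HHG), and where the difficulty lies. We construct a torsion-free uniform lattice in a product of two trees whose conjugator length function is exponential and whose conjugacy problem is PSPACE-complete. This matches the general upper bounds for HHGs, CAT(0) groups and biautomatic groups. In the other direction, every HHG has finitely many hierarchically quasiconvex subgroups, each a coarse product, that account for all superlinear conjugator length. The second result grows out of the pigeonhole argument with which Azuelos and Hagen close up quasiflats.

## 1. Introduction

Under non-positive curvature, one usually compares two conjugate isometries by comparing the sets of points that they move least. Two classical cases show how different the outcome can be. In a hyperbolic group, an element of infinite order has a coarsely unique axis. A conjugator need only bring two axes together and slide along one of them for less than a period, so it can be chosen of linear length. In a CAT(0) group, the minset of an element may be much larger than a line. The centraliser still acts on it cocompactly, but this is proved by counting, and the resulting bound on conjugators is exponential [BH, III.Γ.1].

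To make this precise, fix a word metric on a group $G$. The *conjugator length* $\mathrm{CL}_G(n)$ is the least $k$ such that, whenever $u,v$ are conjugate and $|u|+|v|\le n$, some $g$ with $|g|\le k$ satisfies $g^{-1}ug=v$.

The exponential bound holds for every semihyperbolic group [AlB]. This class contains the CAT(0) groups, the biautomatic groups, for which the argument goes back to [GS], and the HHGs [HHP]. The same argument puts the conjugacy problem in PSPACE (Proposition 2.4).

In the main examples, the truth is far better. Mapping class groups have linear conjugator length [MM, T], and the conjugacy problem in compact special groups can be solved in linear time [CGW]. Abbott and Behrstock proved a linear bound for Morse elements of any HHG and, under extra algebraic hypotheses, for suitable powers of all elements of infinite order [AB].

This leaves the question of whether every HHG has linear, or at least polynomial, conjugator length and a tractable conjugacy problem. As far as we know, it was also open for CAT(0) groups and for biautomatic groups. The groups with unsolvable conjugacy problem in [Br] and [OS] are respectively combable and of quadratic Dehn function, but they cannot be semihyperbolic.

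Azuelos and Hagen recently proved a flat torus theorem and a quasiflat closing theorem for HHGs [AH]. They pass from geometry to algebra by a pigeonhole argument, which appears in two forms.

- Along a coarse minset of $u$, label the point $x$ by $x^{-1}ux$. There are finitely many labels, and two points with the same label differ by an element of the centraliser [AH, Cor. 7.6].
- Along the product region of a minimal unbounded domain $U$, the label $x^{-1}U$ plays the same role and produces elements of the stabiliser [AH, Lem. 7.12].

We use the second form for Theorem 1.2. In the first, as in the classical counting argument, the labels are the vertices of a finite graph. We show that this graph can be made to carry out an arbitrary linear-space computation, and so answer the question in the negative.

**Theorem 1.1.** *There is a finite square complex with one vertex, whose universal cover is a product of two trees, and whose fundamental group $\Gamma$ has the following properties.*

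1. *There is $C$ such that $2^{n/C}\le \mathrm{CL}_\Gamma(n)\le 2^{Cn}$ for all large $n$.*
2. *The conjugacy problem in $\Gamma$ is PSPACE-complete under polynomial-time many-one reductions.*

The group $\Gamma$ is torsion-free, CAT(0), cocompactly cubulated, biautomatic [NR], and an HHG [BHS1]. So the general upper bounds are sharp in each of these classes.

### 1.1. Conjugacy and product regions

It is no accident that $\Gamma$ acts on a product. Using the second form of the pigeonhole argument, we prove that conjugators in an HHG are short away from finitely many product subgroups.

**Theorem 1.2.** *Let $G$ be an HHG. There are a constant $C$ and a finite set $\mathcal P$ of hierarchically quasiconvex subgroups, each quasi-isometric to a product of two unbounded spaces, with the following property. If $u,v\in G$ are conjugate and $n=|u|+|v|$, then one of the following holds.*

1. *Some $g$ with $|g|\le Cn$ satisfies $g^{-1}ug=v$.*
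2. *There are $P\in\mathcal P$ and $a,b\in G$ of length at most $Cn$ such that $a^{-1}ua$ and $b^{-1}vb$ lie in $P$, and every $g$ with $g^{-1}ug=v$ lies in $aPb^{-1}$.*

*In particular, $\mathrm{CL}_G(n)\le Cn+C\max_{P\in\mathcal P}\mathrm{CL}_P(Cn)$.*

There is no hypothesis on the HHG structure, and there is no need to pass to powers or to exclude torsion. The theorem is an analogue of the reductions to peripheral subgroups in relatively hyperbolic groups [Bu, AS]. As an illustration, we improve the quadratic bound of [BD, Sa] for non-geometric 3-manifolds.

**Corollary 1.3.** *The fundamental group of a closed, orientable, irreducible, non-geometric 3-manifold has linear conjugator length.*

### 1.2. Sketch of the proofs

For Theorem 1.2, we enlarge each unbounded domain $U$ to a domain $U^+$ with the same unbounded orthogonal domains, to which the pigeonhole argument applies. An element of infinite order then determines a family of such domains. Its product region lies within linear distance of the identity, and its stabiliser acts coboundedly. Conjugators must respect these families.

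The proof of Theorem 1.1 uses the graph of labels. For a suitable element of a lattice in a product of trees, a step across the minset is a row of square tiles whose two ends agree. We would like each row to perform one move of a machine.

The obstacle is that a tile must be determined by each of its corners, so a signal cannot simply be passed to a neighbouring tile and absorbed there. We get around this with linear tiles in characteristic $3$. By the Frobenius identity, a row of $3^k$ such tiles is a queue, after a change of basis. One further tile reads from the queue, rewrites, and feeds the result back.

### 1.3. Outline of the paper

Section 2 contains background and the upper bounds. Section 3 constructs the domains $U^+$, and Section 4 proves Theorem 1.2. Section 5, which can be read independently, builds a lattice from any length-preserving rewriting system. Theorem 1.1 and Corollary 1.3 are deduced in Section 6.

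## 2. Background on hierarchically hyperbolic groups

### 2.1. Domains and product regions

Let $(G,\mathfrak S)$ be an HHG in the sense of [BHS2], with word metric $d$. Each domain $W\in\mathfrak S$ has a hyperbolic space $\mathcal CW$ and a projection $\pi_W\colon G\to\mathcal CW$, which we take to be uniformly coarsely surjective. We call $W$ *unbounded* if $\mathcal CW$ is unbounded.

We say that $\rho^V_W$ is *defined* if $V\sqsubsetneq W$ or $V\pitchfork W$. Equivalently, $W$ is neither nested in nor orthogonal to $V$. The group $G$ acts on $\mathfrak S$ with finitely many orbits, and we arrange that the projections and the sets $\rho^V_W$ are exactly equivariant [DHS2, §2.1]. The distance $d_W$ between two sets means the diameter of their union, and we suppress $\pi_W$ from the notation.

An *orthogonal family* is a possibly empty set of pairwise orthogonal unbounded domains. Its cardinality is at most a constant $\chi$ [BHS2, Lem. 2.1]. For a set $\mathcal V$ of domains, $\mathcal V^\perp$ denotes the set of *unbounded* domains orthogonal to every member of $\mathcal V$.

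Fix a constant $E$ large enough for the following facts. They come from the axioms, the realisation theorem and the distance formula [BHS2, §§1, 3–5], together with [DHS1, Lem. 1.5].

**(F1)** Bounded domains have diameter at most $E$, and each $\pi_W$ is $(E,E)$-coarsely Lipschitz. If $V\pitchfork W$, then $\min\{d_V(x,\rho^W_V),d_W(x,\rho^V_W)\}\le E$ for all $x$.

**(F2)** If $U\perp V$ or $U\sqsubseteq V$, and both $\rho^U_W$ and $\rho^V_W$ are defined, then $d_W(\rho^U_W,\rho^V_W)\le E$.

**(F3)** If $d_V(x,y)>E$ and $\rho^V_W$ is defined, then $d_W(x,\rho^V_W)\le d_W(x,y)+E$.

**(F4)** For each $x,y$, only finitely many $V$ satisfy $d_V(x,y)>E$. For each $r$ there is $C$ such that, if $d_W(x,y)\le d_W(x',y')+r$ for all $W$, then $d(x,y)\le Cd(x',y')+C$.

**(F5)** For each orthogonal family $\mathcal V$ and all $x,y\in G$, there is a point $\Phi_{\mathcal V}(x,y)\in G$ whose projection to $\mathcal CW$ is $E$-close to:

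- that of $x$, if $W$ is nested in a member of $\mathcal V$;
- that of $y$, if $W$ is orthogonal to every member of $\mathcal V$;
- $\rho^V_W$, whenever $V\in\mathcal V$ and this is defined.

Every domain falls under exactly one of these three cases.

The *product region* $P_{\mathcal V}$ is the set of $x$ such that $d_W(x,\rho^V_W)\le E$ whenever $V\in\mathcal V$ and $\rho^V_W$ is defined. It contains the image of $\Phi_{\mathcal V}$, it is hierarchically quasiconvex, and $gP_{\mathcal V}=P_{g\mathcal V}$. It is quasi-isometric to a product with one unbounded factor for each member of $\mathcal V$ and one further factor, which is unbounded if $\mathcal V^\perp\neq\emptyset$. For $\mathcal V=\{V\}$ we write $\Phi_V$ and $P_V$.

We also need Durham's strong passing-up lemma.

**Lemma 2.1** ([D, Prop. 4.3]). *For every sufficiently large $K$ there is $N$ such that the following holds. Let $x,y\in G$, and let $\mathcal M$ be a set of more than $N$ domains $M$ with $d_M(x,y)>K$. Then there are $M,M'\in\mathcal M$, both properly nested in a domain $W$, with $d_W(x,y)>K$ and $d_W(\rho^M_W,\rho^{M'}_W)>K$.*

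### 2.2. Individual elements

Let $\mathrm{Big}(u)$ be the set of domains in which $\langle u\rangle$ has unbounded projection, and put $m=\chi!$.

**Proposition 2.2.** *There is $\tau>0$ such that the following hold for every $u\in G$ of infinite order.*

1. *$\mathrm{Big}(u)$ is a nonempty orthogonal family, and $u^m$ fixes each member $U$ and is loxodromic on $\mathcal CU$. The projections of $\langle u\rangle$ to the other domains have diameter bounded in terms of $u$* [DHS1, §6; DHS2, Thm. 3.1].
2. *For some $U\in\mathrm{Big}(u)$, the stable translation length of $u^m$ on $\mathcal CU$ is at least $\tau$* [AHPZ].

**Theorem 2.3** ([AB, Thm. A]). *There is $C$ such that any two conjugate Morse elements $u,v\in G$ have a conjugator of length at most $C(|u|+|v|)+C$.*

### 2.3. The graph of labels

The next statement is classical. Its proof introduces the graph that we program in Section 5.

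**Proposition 2.4.** *A semihyperbolic group $H$ has at most exponential conjugator length, and its conjugacy problem is in PSPACE.*

*Proof.* Fix an equivariant bounded quasigeodesic bicombing, with constant $K$. Suppose that $g^{-1}ug=v$, and let $1=g_0,\dots,g_k=g$ be the combing line, whose steps have length at most $K$. Its translate by $u$ has endpoints at distances $|u|$ and $|v|$ from $1$ and $g$. Hence all the labels $g_i^{-1}ug_i$ have length at most $r=K(|u|+|v|)+K$.

Form a graph on the ball of radius $r$ by joining $w$ to $s^{-1}ws$ whenever $|s|\le K$. Then $u$ and $v$ are conjugate if and only if they lie in the same component. The graph has exponentially many vertices, which gives the first claim.

The Dehn function of $H$ is at most quadratic, so the word problem is in NP. A path in the graph can therefore be guessed and checked, one edge at a time, in polynomial space. Savitch's theorem gives the second claim. ∎

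## 3. Periodic product regions

Azuelos and Hagen show that the product regions of minimal unbounded domains form a locally finite family, and they point out that this can fail for other domains. In this section we repair an arbitrary unbounded domain by enlarging it. The use of double orthogonal complements is modelled on the cubical work of Hagen and Susse [HS].

**Proposition 3.1.** *There is a $G$-equivariant map $U\mapsto U^+$, from the set of unbounded domains to itself, such that:*

1. *$U\sqsubseteq U^+$ and $\{U\}^\perp=\{U^+\}^\perp$;*
2. *only finitely many domains of the form $U^+$ satisfy $1\in P_{U^+}$.*

We begin with a version of the pigeonhole argument that needs no minimality, because it moves only in the orthogonal directions.

**Lemma 3.2.** *Let $\mathcal V$ be an orthogonal family, and let $H$ be its pointwise stabiliser. There is $R$ such that, for each $x\in G$, some $h\in H$ satisfies $d_W(h,x)\le R$ for every domain $W$ orthogonal to all members of $\mathcal V$.*

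*Proof.* For each $V\in\mathcal V$, choose $y_V$ with $d_V(1,y_V)>3E$. Given $x$, put $p=\Phi_{\mathcal V}(1,x)$ and $q_V=\Phi_{\mathcal V}(y_V,x)$. Then $d_V(p,q_V)>E$. Also $d_W(p,q_V)\le d_W(1,y_V)+2E$ for all $W$, so (F4) gives $d(p,q_V)\le r$, with $r$ independent of $x$.

It follows that $d_{p^{-1}V}(1,z)>E$ for some $z$ with $|z|\le r$. By (F4) and local finiteness of $G$, the label $(p^{-1}V)_{V\in\mathcal V}$ takes finitely many values as $x$ varies.

Choose points $p_1,\dots,p_k$ realising these values. If $p$ has the same label as $p_i$, then $h=pp_i^{-1}$ lies in $H$, and $d(h,p)=|p_i|$. Since $p$ is $E$-close to $x$ in each domain orthogonal to $\mathcal V$, the lemma follows from (F1). ∎

The next lemma is a relative of the theorem of Petyt and Spriano on maximal unbounded domains [PS].

**Lemma 3.3.** *If $\mathcal V$ is an orthogonal family, then so is the set $\mathcal M$ of $\sqsubseteq$-maximal elements of $\mathcal V^\perp$.*

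*Proof.* Let $H$ and $R$ be as in Lemma 3.2. The group $H$ permutes $\mathcal M$. Take $K>2E$ and $N$ as in Lemma 2.1.

*Claim.* For each $y$, at most $N$ elements $M\in\mathcal M$ satisfy $d_M(1,y)>K$.

Otherwise, Lemma 2.1 provides $M,M'\sqsubsetneq W$, and $W$ is unbounded by (F1). Let $V\in\mathcal V$. Since $M\perp V$, the domain $W$ is not nested in $V$. If it were not orthogonal to $V$, then $\rho^V_W$ would be defined. By (F2) it would be $E$-close to both $\rho^M_W$ and $\rho^{M'}_W$, which is impossible. So $W\in\mathcal V^\perp$, contrary to the maximality of $M$. This proves the claim.

Let $k\le N$ be the largest integer such that, for every $T$, some $y$ has $d_M(1,y)>T$ for $k$ different $M\in\mathcal M$. Fix $T$ for which no $y$ achieves this with $k+1$ elements.

Distinct elements of $\mathcal M$ are not nested, so suppose that $M_1,M_2\in\mathcal M$ are transverse. Choose $r$ to bound $d_{M_1}(1,\rho^{M_2}_{M_1})$ and $d_{M_2}(1,\rho^{M_1}_{M_2})$, and also $d_W(1,\Phi_{M_i}(1,1))$ for all $W$ and $i=1,2$. Choose $y$ and a $k$-element set $\mathcal K\subseteq\mathcal M$ with
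$$d_M(1,y)>T+R+r+3E\qquad\text{for all }M\in\mathcal K.$$
Let $h\in H$ be provided by Lemma 3.2 for the point $y$.

Suppose that $hM_1\notin\mathcal K$. Pick $z$ with $d_{hM_1}(1,hz)>T+E$, and put $y'=h\Phi_{M_1}(z,1)$. Then $d_{hM_1}(1,y')>T$. No $M\in\mathcal K$ is nested in $hM_1$, so (F5) gives $d_M(y',h\Phi_{M_1}(1,1))\le 2E$. Thus $d_M(y',y)\le 2E+r+R$, and $d_M(1,y')>T$. This contradicts the choice of $T$.

Hence $hM_1\in\mathcal K$, and likewise $hM_2\in\mathcal K$. But then
$$d_{hM_1}(1,\rho^{hM_2}_{hM_1})\ \ge\ d_{hM_1}(1,y)-R-r\ >\ E,$$
and the same holds with the indices exchanged. This contradicts (F1). ∎

*Proof of Proposition 3.1.* Let $U$ be unbounded. Let $\mathcal V$ be the set of maximal elements of $\{U\}^\perp$, and let $\mathcal M$ be the set of maximal elements of $\mathcal V^\perp$. Both are orthogonal families, by Lemma 3.3. Since $U\in\mathcal V^\perp$, it is nested in exactly one member of $\mathcal M$, which we call $U^+$. The construction is equivariant.

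Every element of $\{U\}^\perp$ is nested in a member of $\mathcal V$, so it is orthogonal to $U^+$. The reverse inclusion follows from $U\sqsubseteq U^+$. This proves (1).

For (2), take $H$ and $R$ from Lemma 3.2, applied to $\mathcal V$. For each $M\in\mathcal M$, choose $y_M$ with $d_M(1,y_M)>R+2E$. Let $x\in P_{U^+}$, and let $h\in H$ be provided by that lemma. Put $M=h^{-1}U^+\in\mathcal M$ and
$$y=\Phi_{U^+}(hy_M,x).$$
Then $d_{U^+}(x,y)>E$.

If $W\sqsubseteq U^+$, then $W$ is orthogonal to $\mathcal V$, so $d_W(x,y)\le R+d_{h^{-1}W}(1,y_M)+E$. For all other $W$ we have $d_W(x,y)\le 2E$, because $x\in P_{U^+}$. So $d(x,y)$ is bounded independently of $x$. By (F4), the label $x^{-1}U^+$ takes finitely many values as $x$ ranges over $P_{U^+}$.

If $1\in P_{gU^+}$, then $g^{-1}\in P_{U^+}$, so $gU^+$ is one of these values. As there are finitely many orbits of domains, (2) follows. ∎

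Let $\mathcal F$ be the set of nonempty orthogonal families $\mathcal W$ that consist of domains of the form $U^+$ and satisfy $1\in P_{\mathcal W}$.

**Corollary 3.4.** *The set $\mathcal F$ is finite. For $\mathcal W\in\mathcal F$, the setwise stabiliser of $\mathcal W$ acts coboundedly on $P_{\mathcal W}$. It is therefore hierarchically quasiconvex, finitely generated and undistorted.*

*Proof.* Finiteness follows from Proposition 3.1(2). For $x\in P_{\mathcal W}$, the label $x^{-1}\mathcal W$ lies in $\mathcal F$, and two points with the same label differ by an element of the stabiliser. So the stabiliser has finitely many orbits in $P_{\mathcal W}$, and it lies at finite Hausdorff distance from that set. ∎

## 4. Localising conjugators

In this section we prove Theorem 1.2. The letter $C$ denotes a constant depending only on $(G,\mathfrak S)$, which may increase from line to line. Elements of finite order are handled by a fixed point in an injective space, as in [HHP] and [AH, §4].

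**Lemma 4.1.** *Conjugate elements $u,v$ of finite order have a conjugator of length at most $C(|u|+|v|)$.*

*Proof.* We may assume $u\ne1$. By [HHP], finite subgroups of $G$ have bounded order, and $G$ acts properly and coboundedly on an injective metric space. Fix a basepoint $o$ in that space.

The orbit $\langle u\rangle o$ has diameter $R\le C|u|$. The set $\bigcap_j B(u^jo,R)$ is nonempty, bounded and $u$-invariant. It is injective, being an intersection of balls, so it contains a fixed point of $u$ [L, Prop. 1.2]. Choosing $a\in G$ with $ao$ close to this point gives $|a|\le C|u|$ and $|a^{-1}ua|\le C$.

Do the same for $v$. There are finitely many pairs of conjugate elements of length at most $C$, and the lemma follows. ∎

For $u$ of infinite order, let $\mathcal U(u)$ be the set of $U\in\mathrm{Big}(u)$ on which $u^m$ has stable translation length at least $\tau$. Put
$$\mathcal W(u)=\{U^+:U\in\mathcal U(u)\}.$$
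This is a nonempty orthogonal family, by Propositions 2.2 and 3.1(1). Moreover,
$$\mathcal W(g^{-1}ug)=g^{-1}\mathcal W(u)\qquad\text{for all }g\in G.\tag{4.1}$$
In particular, $u$ stabilises $\mathcal W(u)$.

**Lemma 4.2.** *There is $a\in P_{\mathcal W(u)}$ with $|a|\le C|u|$.*

*Proof.* Fix $k$ with $k\tau>E$, so that $d_U(1,u^{mk})>E$ for each $U\in\mathcal U(u)$. Let $a=\Phi_{\mathcal W(u)}(1,1)$. We claim that, for every domain $W$,
$$d_W(1,a)\le d_W(1,u^{mk})+3E.$$

This is clear if $W$ is bounded, or if it falls under one of the first two cases of (F5). Otherwise $W$ is unbounded and $\rho^{U^+}_W$ is defined for some $U\in\mathcal U(u)$. By Proposition 3.1(1), $W$ is neither nested in nor orthogonal to $U$, so $\rho^U_W$ is defined. The claim now follows from (F5), (F2) and (F3).

By (F4), $|a|\le C|u^{mk}|+C$, which suffices. ∎

**Lemma 4.3.** *If $\mathcal W(u)$ has one element and $\mathcal W(u)^\perp=\emptyset$, then $u$ is Morse.*

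*Proof.* Let $U\in\mathcal U(u)$. No unbounded domain is orthogonal to $U$, so $\mathrm{Big}(u)=\{U\}$. By Proposition 2.2(1), $\langle u\rangle$ projects to a quasigeodesic in $\mathcal CU$ and to uniformly bounded sets elsewhere. The uniqueness axiom then shows that $\langle u\rangle$ is hierarchically quasiconvex.

The only domain in which it has large projection is $U$, and all domains orthogonal to $U$ have diameter at most $E$. So $\langle u\rangle$ satisfies the orthogonal projection dichotomy of [RST]. By the main theorem of that paper, a hierarchically quasiconvex subset with this property is Morse. ∎

*Proof of Theorem 1.2.* Let $\mathcal P$ consist of the stabilisers of those $\mathcal W\in\mathcal F$ for which $|\mathcal W|\ge2$ or $\mathcal W^\perp\ne\emptyset$. By Corollary 3.4 and Section 2.1, this is a finite set of subgroups of the required kind.

If $u$ has finite order or is Morse, then conclusion (1) holds by Lemma 4.1 or Theorem 2.3. Assume that neither is the case.

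Apply Lemma 4.2 to $u$ and $v$, obtaining $a$ and $b_0$. The families $\mathcal W:=a^{-1}\mathcal W(u)$ and $b_0^{-1}\mathcal W(v)$ belong to $\mathcal F$, and they lie in the same orbit by (4.1). Since $\mathcal F$ is finite, multiplying $b_0$ on the right by an element of bounded length gives $b$ with $b^{-1}\mathcal W(v)=\mathcal W$.

By Lemma 4.3, the stabiliser $P$ of $\mathcal W$ belongs to $\mathcal P$. It contains $a^{-1}ua$ and $b^{-1}vb$. If $g^{-1}ug=v$, then (4.1) gives
$$a^{-1}gb\,\mathcal W=a^{-1}g\,\mathcal W(v)=a^{-1}\mathcal W(u)=\mathcal W,$$
so $g\in aPb^{-1}$. This is conclusion (2).

In particular, $a^{-1}ua$ and $b^{-1}vb$ are conjugate in $P$. The inequality for $\mathrm{CL}_G$ follows because $P$ is undistorted. ∎

## 5. Computing along a minset

Let $\Sigma$ be a finite alphabet, let $d\ge2$, and let $\mathcal R$ be a finite set of pairs of distinct words in $\Sigma^d$. A *rewrite* of a cyclic word replaces a subword equal to one member of a pair by the other member. For words $z,z'$ of the same length, let $D(z,z')\in\mathbb N\cup\{\infty\}$ be the least number of rewrites taking the cyclic word $z$ to the cyclic word $z'$. The goal of this section is the following.

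**Theorem 5.1.** *There is a finite square complex with one vertex, whose universal cover is a product of two trees, and whose fundamental group $\Gamma$ has the following property. For each power $n$ of $3$, there is a map $z\mapsto\hat z$ from $\Sigma^{n+d}$ to words of length $n+1$ in the generators of $\Gamma$, computable in time polynomial in $n$, such that:*

1. *$\hat z$ and $\hat z'$ are conjugate if and only if $D(z,z')<\infty$;*
2. *every conjugator between them has length at least $D(z,z')$.*

### 5.1. Tiles and closed rows

Let $\mathsf H$ and $\mathsf V$ be finite sets of *horizontal* and *vertical* letters. A *tile* is a square with left and right labels $l,r\in\mathsf V$, and bottom and top labels $b,t\in\mathsf H$. A set of tiles is *complete* if, at each of the four corners, every pair in $\mathsf V\times\mathsf H$ occurs in exactly one tile. In that case, define
$$\Gamma=\langle\,\mathsf H\sqcup\mathsf V\mid br=lt\text{ for each tile}\,\rangle .$$

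The link of the vertex of the presentation complex is a complete bipartite graph, so the universal cover is a product of two trees [W, BM]. The sets $\mathsf H$ and $\mathsf V$ freely generate subgroups $F(\mathsf H)$ and $F(\mathsf V)$. Each $g\in\Gamma$ is uniquely of the form $wh$, with $w\in F(\mathsf V)$ and $h\in F(\mathsf H)$, and $|g|=|w|+|h|$.

A *row* is a horizontal sequence of tiles whose adjacent labels match. If its bottom and top words are $u,u'$ and its end labels are $l,r$, then $ur=lu'$ in $\Gamma$. The row is *closed* if $l=r$, in which case $u'=l^{-1}ul$. Let $\mathcal G$ be the undirected graph whose vertices are the positive words in $\mathsf H$, with an edge between the bottom and top of each closed row.

**Lemma 5.2.** *Positive words in the same component of $\mathcal G$ are conjugate in $\Gamma$. Conversely, if $u,v$ are positive words and $g^{-1}ug=v$, then $\mathcal G$ contains a path of length at most $|g|$ from $u$ to a cyclic permutation of $v$.*

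*Proof.* The first assertion is clear. For the second, write $g=wh$ with $w=r_1^{\epsilon_1}\cdots r_k^{\epsilon_k}$ reduced, so that $uw=w(hvh^{-1})$.

Completeness gives a row with any prescribed right end and any prescribed bottom word. It also gives one with any prescribed right end and top word. Starting from $u_0=u$, we therefore obtain rows expressing relations
$$u_{i-1}r_i^{\epsilon_i}=l_i^{\epsilon_i}u_i,$$
where each $u_i$ is positive. Thus $uw=l_1^{\epsilon_1}\cdots l_k^{\epsilon_k}u_k$.

Uniqueness of the normal form gives $l_1^{\epsilon_1}\cdots l_k^{\epsilon_k}=w$ in $F(\mathsf V)$, and $u_k=hvh^{-1}$ in $F(\mathsf H)$. Since $w$ is reduced of length $k$, we have $l_i=r_i$ for all $i$, so every row is closed. Finally, positive words that are conjugate in a free group are cyclic permutations of one another. ∎

Geometrically, the minset of a nonempty positive word $u$ is the product of its axis in the horizontal tree with its fixed subtree in the vertical tree. The component of $u$ in $\mathcal G$ records the labels $w^{-1}uw$ along that subtree.

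### 5.2. Memory

Let $B$ be a finite vector space over $\mathbb F_3$. For $x,a\in B$, the *memory tile* has

$$\text{left }x,\qquad\text{bottom }a,\qquad\text{right }x+a,\qquad\text{top }x-a .$$

Any two adjacent labels determine $x$ and $a$. Linear tiles of this kind occur in the theory of bireversible automata [GM, BDR], and the use of the Frobenius identity below is familiar from additive cellular automata [MOW].

**Lemma 5.3.** *Let $n$ be a power of $3$. There is a linear bijection $\mu\colon B^n\to B^n$, computable and invertible in time polynomial in $n$, with the following property. Suppose that a row of $n$ memory tiles has left end $x$ and bottom $\mathbf a$, and write $\mu(\mathbf a)=(m_1,\dots,m_n)$. Then its right end is $x+m_1$, and its top $\mathbf a'$ satisfies*
$$\mu(\mathbf a')=(m_2,\dots,m_n,\;x-m_1).$$

*Proof.* Identify $\mathbf a=(a_1,\dots,a_n)$ with $\sum_i a_it^{i-1}$ in $B\otimes\mathbb F_3[t]/(t^n)$. Let $c(\mathbf a)=\sum_i a_i$, which is the coefficient of $t^{n-1}$ in $\mathbf a/(1-t)$. The right end of the row is $x+c(\mathbf a)$.

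We have $a_i'=x+a_1+\dots+a_{i-1}-a_i$. That is,
$$\mathbf a'=\lambda\mathbf a+\frac{x}{1-t},\qquad\text{where }\lambda=\frac t{1-t}-1=-\frac{1+t}{1-t}.$$
As $n$ is a power of $3$, we have $(1\pm t)^n=1$ in $\mathbb F_3[t]/(t^n)$, and hence $\lambda^n=-1$.

Let $\gamma_j$ be the coefficient of $t^{n-1}$ in $\lambda^j/(1-t)^2$. For $0\le j\le n-2$,
$$\frac{\lambda^j}{(1-t)^2}=(-1)^j(1+t)^j(1-t)^{n-j-2}$$
is a polynomial of degree $n-2$, so $\gamma_j=0$. For $j=n-1$, the left side equals $(1+t)^{n-1}/(1-t)$, so $\gamma_{n-1}=2^{n-1}=1$.

Define $\mu(\mathbf a)=(m_1,\dots,m_n)$ by $m_j=c(\lambda^{j-1}\mathbf a)$. The $j$-th coordinate of $\mu(\mathbf a')$ is $c(\lambda^j\mathbf a)+\gamma_{j-1}x$. This equals $m_{j+1}$ for $j<n$, and $x-m_1$ for $j=n$, as required.

Starting from $\mathbf a=0$ and stacking $n$ rows with suitable left ends, we can reach any value of $\mu$. So $\mu$ is surjective, and hence bijective. The complexity claims follow by linear algebra. ∎

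### 5.3. Control

Choose $B$ large enough that we may regard $\Sigma$ as a subset of $B$. Let $\Theta$ be the set of permutations of $B^d$ consisting of the identity and the transpositions of the pairs in $\mathcal R$. Put
$$\mathsf V=B\times\Theta,\qquad \mathsf H=\{[a]:a\in B\}\sqcup\{\langle s\rangle:s\in B^d\}.$$
Both vertical labels of a tile will have the same $\Theta$-coordinate, so we describe the tiles for a fixed $\theta\in\Theta$ and suppress it.

- We use all memory tiles, with horizontal labels written in square brackets.
- For each $s\in B^d$ and $m\in B$, write $\theta(s)=(o,s_2,\dots,s_d)$ and $s'=(s_2,\dots,s_d,m)$. We use the *control tile* with

$$\text{left }o-m,\qquad\text{bottom }\langle s\rangle,\qquad\text{right }o+m,\qquad\text{top }\langle s'\rangle .$$

**Lemma 5.4.** *This set of tiles is complete.*

*Proof.* Fix $\theta$. There are $|B|^2$ memory tiles and $|B|^{d+1}$ control tiles. These are also the numbers of possible corners of the two kinds, so it suffices to show that a corner determines its tile. We have seen this for memory tiles.

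For a control tile, the bottom determines $s$ and $o$, after which either vertical label determines $m$. The top determines $s_2,\dots,s_d$ and $m$. Either vertical label then determines $o$, hence $\theta(s)$, and hence $s$. ∎

*Proof of Theorem 5.1.* Let $\Gamma$ be the group defined by these tiles. Given $z\in B^{d+n}$, write $z=(s,m_1,\dots,m_n)$ with $s\in B^d$, and define
$$\hat z=\langle s\rangle[a_1]\cdots[a_n],\qquad\text{where }\mathbf a=\mu^{-1}(m_1,\dots,m_n).$$
This is a bijection onto the set of words consisting of one control letter followed by $n$ memory letters. That set is a union of components of $\mathcal G$.

Consider a row with bottom $\hat z$. Its vertical labels share a coordinate $\theta$, and it is determined by $\theta$ and the parameter $m$ of its control tile. Its left end is $o-m$. By Lemma 5.3, applied with $x=o+m$, its right end is $o+m+m_1$. The row is therefore closed if and only if $m_1=-2m$, which in characteristic $3$ means $m=m_1$.

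So there is exactly one closed row for each $\theta$. In this row $x-m_1=o$, and Lemma 5.3 shows that the top word is $\hat z'$, where
$$z'=(s_2,\dots,s_d,\;m_1,m_2,\dots,m_n,\;o).$$
In other words, $z'$ is obtained by applying $\theta$ to the first $d$ letters of $z$ and then rotating by one place.

Taking $\theta$ to be the identity realises every rotation. Combining rotations with the other elements of $\Theta$ realises every rewrite. Conversely, each edge of $\mathcal G$ at $\hat z$ changes the cyclic word $z$ by at most one rewrite. Thus $\hat z$ and $\hat z'$ lie in the same component if and only if $D(z,z')<\infty$, and their distance in $\mathcal G$ is at least $D(z,z')$.

The only cyclic permutation of $\hat z'$ that begins with a control letter is $\hat z'$ itself. Both assertions now follow from Lemma 5.2. ∎

## 6. Applications

### 6.1. Exponential conjugators and PSPACE-completeness

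We feed a Turing machine into Theorem 5.1. The passage from machines to symmetric rewriting is Post's [P], and its length-preserving form is used in [BJMOW].

*Proof of Theorem 1.1.* Fix a PSPACE-complete language $\Lambda$ that is decidable in linear space, such as the set of true quantified Boolean formulas. We use a deterministic machine for $\Lambda$ with a circular tape carrying an end marker.

A *configuration* is a cyclic word over a finite alphabet $\Sigma$ that contains exactly one state symbol. A move replaces the three-letter subword centred at the state symbol by another three-letter word containing one state symbol. At most one move applies to any configuration.

We arrange that the machine first runs a binary counter through the whole tape on a spare track, then decides the input, and finally erases the tape if it accepts. There is then a constant $c$ such that, for each input $y$ and each $N\ge c|y|+c$, the following hold.

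- The initial configuration $I_N(y)$, consisting of $y$ padded with blanks to length $N$, is computable in time polynomial in $N$. So is the erased accepting configuration $A_N$, to which no move applies.
- The machine passes from $I_N(y)$ to $A_N$ if and only if $y\in\Lambda$. In that case it makes at least $2^{N-3}$ moves.

Let $\mathcal R$ be the set of pairs of three-letter words given by the moves. A rewrite of a configuration is a move performed forwards or backwards.

Consider a shortest sequence of rewrites from $I_N(y)$ to $A_N$. Its last step is a forward move, since no move applies to $A_N$. Each configuration has at most one successor and none is repeated, so, working backwards, every step is a forward move. Hence $D(I_N(y),A_N)$ is finite if and only if $y\in\Lambda$, and it is then at least $2^{N-3}$.

Let $\Gamma$ be given by Theorem 5.1, with $d=3$. For an input $y$, let $n$ be the least power of $3$ such that $N=n+3\ge c|y|+c$. The words $\widehat{I_N(y)}$ and $\widehat{A_N}$ are computable from $y$ in polynomial time, and they are conjugate if and only if $y\in\Lambda$. So the conjugacy problem in $\Gamma$ is PSPACE-hard.

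Now fix $y\in\Lambda$, and let $n$ range over all large powers of $3$. The two words have length $n+1$, and every conjugator between them has length at least $2^n$. Thus $\mathrm{CL}_\Gamma(2n+2)\ge2^n$. As $\mathrm{CL}_\Gamma$ is non-decreasing, this gives the lower bound in (1).

Finally, $\Gamma$ is CAT(0) and hence semihyperbolic, so both upper bounds follow from Proposition 2.4. ∎

### 6.2. Three-manifold groups

**Lemma 6.1.** *Let $P$ be a finitely generated group with an undistorted infinite cyclic normal subgroup $Z=\langle z\rangle$ such that $P/Z$ is hyperbolic. Then $\mathrm{CL}_P$ is at most linear.*

*Proof.* Let $u,v$ be conjugate, with $1\le|u|+|v|\le n$, and write bars for images in $P/Z$. We use two standard facts about the hyperbolic group $P/Z$. Its conjugator length is linear, and the centraliser of $\bar u$ is generated by elements of length $O(n)$. The second follows from a quasi-axis if $\bar u$ has infinite order. In the torsion case it follows from the first, because there are finitely many conjugacy classes of torsion elements and their centralisers are finitely generated.

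After conjugating $v$ by an element of length $O(n)$, we may assume $\bar v=\bar u$. Let $K\le P$ be the preimage of the centraliser of $\bar u$. Then $v$ lies in the $K$-conjugacy class of $u$, which is contained in $uZ$. We claim that this class is a union of at most two $Z$-conjugacy classes.

If $u$ inverts $z$, this holds for all of $uZ$. Suppose that $u$ commutes with $z$, and let $K_0$ be the centraliser of $z$ in $K$, which has index at most $2$. The formula $g^{-1}ug=uz^{k(g)}$ defines a homomorphism $k\colon K_0\to\mathbb Z$. If $\bar u$ has infinite order, then $k$ vanishes on the finite-index subgroup $\langle u,z\rangle$. If $\bar u$ has finite order $r$, then $u^r\in Z$, and so $rk=0$. In either case $k=0$, and the claim follows.

Hence there is $g_0$ such that $v$ is $Z$-conjugate to $g_0^{-1}ug_0$, where $g_0$ is either trivial or a lift of one generator of length $O(n)$. If $u$ commutes with $z$, these two elements are equal. Otherwise they are conjugate by some $z^j$, where $z^{2j}$ has length $O(n)$. Since $Z$ is undistorted, $|j|=O(n)$. ∎

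*Proof of Corollary 1.3.* The group $G$ in question is an HHG [HRSS], so its cyclic subgroups are undistorted by Proposition 2.2. Let $P\in\mathcal P$ be as in Theorem 1.2. Being quasi-isometric to a product of two unbounded spaces, $P$ is neither virtually cyclic nor acylindrically hyperbolic [Si].

The action of $G$ on the JSJ tree is acylindrical [WZ], so $P$ fixes a vertex [O]. If that vertex is a hyperbolic piece, then $P$ is parabolic and isomorphic to $\mathbb Z^2$. If it is a Seifert piece, then $P$ meets the fibre subgroup nontrivially, since otherwise $P$ would be virtually free. The quotient of $P$ by this intersection is finitely generated and virtually free.

Lemma 6.1 applies in both cases, and Theorem 1.2 completes the proof. ∎
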